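# All polychromatic arm exponents of the critical FK-Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the arm exponent of every polychromatic colour pattern for the critical FK-Ising model on $\mathbb Z^2$, both in the plane and in the half-plane with free, wired or mixed boundary conditions. In the plane, $k$ arms with $a>0$ cyclic colour changes have exponent $((2k+a)^2-4)/96$. In particular the pattern $100100$ has exponent $21/8$, as predicted by Tassion and Wu. In the scaling limit, the estimates are sharp up to multiplicative constants. The proof applies to every $q\in[1,4)$ for which Dobrushin interfaces converge under Carathéodory approximation of domains.

## 1. Introduction

Consider the critical random-cluster (FK) model on $\mathbb Z^2$ with cluster weight $q\in[1,4)$, and put $\kappa=4\pi/\arccos(-\sqrt q/2)\in(4,6]$. The FK-Ising model is $q=2$, $\kappa=16/3$. Open paths have colour 1 and dual-open paths have colour 0. Let $\Lambda_r=[-r,r]^2$.

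For $\sigma\in\{0,1\}^k$, let $\pi_\sigma(r,R)$ be the probability that $k$ vertex-disjoint paths of colours $\sigma_1,\dots,\sigma_k$, in counterclockwise order, cross $\Lambda_R\setminus\Lambda_r$.

In the half-plane we record the boundary conditions as two extra letters. Given a word $w=w_0w_1\cdots w_kw_{k+1}$, give the positive axis colour $w_0$ and the negative axis colour $w_{k+1}$, where 1 means wired and 0 means free. Let $\pi^+_w(r,R)$ be the probability that vertex-disjoint paths of colours $w_1,\dots,w_k$, in counterclockwise order, cross the half-annulus. These paths may not touch a boundary arc of their own colour.

### Previous results

For site percolation on the triangular lattice, Smirnov and Werner [SmW] found all polychromatic exponents. Their colour-switching argument is not available for FK models.

For FK-Ising, the best result I know is that of Wu [Wu], which builds on [WZ] and includes the universal exponents of [CDH]. It covers alternating arms in the half-plane, and three families in the plane: $(10)^j$, $(10)^j1$ and $01(10)^j$. Wu leaves all other patterns open, noting that it is not clear how to relate them to SLE. She also records the prediction, made with Tassion, that $100100$ has exponent $21/8$.

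The later work I know does not reach these patterns:

- [DMT] proves quasi-multiplicativity for all patterns, and the universal exponents, for $q\in[1,4)$.
- [KL] computes arm exponents for the fuzzy Potts colouring, where the arms are paths of spins.
- [NQSZ] and [Cai] treat monochromatic exponents of percolation.
- The preprint [OAI] proves convergence of interfaces in Jordan domains for $q\in[1,4)$. It deduces the one-arm and even alternating exponents for $q=1$.
- The preprint [MT] gives lower bounds on alternating arm probabilities for general $q$.

### New results

Give a pair of neighbouring letters the weight
$$m(c,c')=\begin{cases}2,& c\ne c',\\ \kappa-4,& c=c'.\end{cases}$$
Let $m(w)$ be the sum of these weights over the consecutive pairs of a word $w$. Let $m_\circ(\sigma)=m(\sigma)+m(\sigma_k,\sigma_1)$ be the cyclic sum. For colours $b,t$, put
$$h(\rho)=\frac{\rho(\rho+4-\kappa)}{4\kappa},\qquad h_{bt}(\rho)=h(\rho)-h(2)\mathbf 1_{b\ne t}.$$
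The function $h_{bt}$ vanishes at $m(b,t)$ and is strictly increasing from there on.

Condition (C) below is convergence of the Dobrushin interface to $\mathrm{SLE}_\kappa$ under Carathéodory approximation. It is stated in Section 2.2, and it is a theorem for $q=2$.

**Theorem 1 (plane).** *Let $q=2$, or more generally let $q\in[1,4)$ satisfy (C). Let $\sigma$ be any non-constant pattern, and put*
$$\alpha_\sigma=\frac{m_\circ(\sigma)^2-(\kappa-4)^2}{8\kappa}.$$
*There are constants $C$ and $r_0$ such that, for all $M\ge2$,*
$$C^{-1}M^{-\alpha_\sigma}\le\liminf_{r\to\infty}\pi_\sigma(r,Mr)\le\limsup_{r\to\infty}\pi_\sigma(r,Mr)\le CM^{-\alpha_\sigma},\tag{1.1}$$
*and, uniformly in $r\ge r_0$,*
$$\pi_\sigma(r,R)=(r/R)^{\alpha_\sigma+o(1)}\qquad\text{as }R/r\to\infty.\tag{1.2}$$

**Theorem 2 (half-plane).** *Under the same assumption, let $w$ be any non-constant word, boundary letters included. Then (1.1) and (1.2) hold for $\pi_w^+$ with the exponent*
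$$\beta_w=h_{w_0w_{k+1}}(m(w)).$$

All nine formulas of [Wu] are special cases. For FK-Ising, a pattern of length $k$ with $a$ cyclic colour changes has
$$\alpha_\sigma=\frac{(2k+a)^2-4}{96}.$$
New values include $\alpha_{1110}=1$, $\alpha_{11100}=35/24$, $\alpha_{111000}=2$ and $\alpha_{100100}=21/8$. Along a free boundary, $k$ disjoint open arms have exponent $(k+1)(k+2)/12$. Even for Wu's interior patterns, (1.1) sharpens the estimate $M^{-\alpha+o(1)}$ of [Wu].

Constant words are not treated. For $q\ne2$ the theorems are conditional: the convergence in [OAI] is stated for Jordan domains, and I do not deduce (C) from it.

### Method

Two neighbouring arms of the same colour are not separated by an interface. We never identify the scaling limit of the second arm. Instead we use cascade relations for extremal length, an idea of Lawler and Werner [LW], and show that they can be **inverted**.

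One Dobrushin interface gives the cost of a colour change. It also gives the cost of a repetition followed by a change. Inverting the cascade isolates the cost of a repetition, and induction then gives every non-constant word.

The SLE martingales are those of [ScW], used as in [Wu, Wu2]. The additivity of $m$ is what Duplantier's quantum gravity heuristics [Dup] would suggest, but these are not used.

## 2. Preliminaries

Constants may depend on $q$, on the pattern and on the exponents involved. We freely use duality, the domain Markov property, monotonicity in boundary conditions, and the RSW and bulk mixing estimates of [DST].

### 2.1 Quads

Let $\mathbb T$ be the triangulation whose vertices are the primal vertices, the dual vertices and the edge midpoints. Each face consists of a midpoint, an endpoint of its primal edge and an endpoint of its dual edge. Primal vertices have colour 1, dual vertices have colour 0, and a midpoint has colour 1 exactly when its edge is open. Arms are then monochromatic paths of $\mathbb T$.

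A *quad* $Q$ is a Jordan domain bounded by a cycle of $\delta\mathbb T$, with four marked corners. They divide the boundary into two *sides* (bottom and top) and two *ends* (left and right). Apart from the corners, the bottom has a prescribed colour $b$ and the top has a prescribed colour $t$. A *boundary condition* is any colouring of the non-interior midpoints that is consistent with this. It induces an FK law inside $Q$.

The *length* $L(Q)$ is defined by uniformizing $Q$ to $(0,L(Q))\times(0,\pi)$ with the ends vertical. It equals $\pi$ times the extremal distance between the ends.

A *crossing of colour $c$* is a simple path joining non-corner vertices of the two ends, whose other vertices are interior and have colour $c$. In particular, crossings avoid the sides. The part of $Q$ above a crossing $\gamma$ is a quad $Q^\gamma$ with bottom $\gamma$.

For a word $u=u_1\cdots u_k$ with $k\ge1$, and for $\lambda\ge0$, set
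$$F_{u,\lambda}(Q)=\max\ e^{-\lambda L(Q^{\gamma_k})}.$$
The maximum is over disjoint crossings $\gamma_1,\dots,\gamma_k$ of colours $u_1,\dots,u_k$, listed from bottom to top. It is 0 if there are no such crossings. Thus $F_{u,0}$ is the indicator of an arm event.

If there is a crossing of colour $c$, there is a lowest one, $\gamma$. It can be found without examining the interior of $Q^\gamma$, and
$$F_{c,\lambda}(Q)=e^{-\lambda L(Q^\gamma)},\qquad F_{cu,\lambda}(Q)=F_{u,\lambda}(Q^\gamma).\tag{2.1}$$

A *subquad* is the part of $Q$ between two disjoint lattice paths from bottom to top. We *restrict* a curve to it by keeping the piece from its last visit to the left path until its next visit to the right path.

Restriction preserves the order of disjoint curves that join two continua lying on opposite sides of the subquad. Indeed, each of the two truncations leaves the endpoints at the other extremity unchanged, and those endpoints determine the order. By the serial rule for extremal length, subquads $Q^i$ with disjoint interiors therefore satisfy
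$$F_{u,\lambda}(Q)\le\prod_iF_{u,\lambda}(Q^i).\tag{2.2}$$

### 2.2 Quoted results

A *Dobrushin domain* is bounded by one arc of colour 1 and one arc of colour 0. Its interface is oriented with colour 1 on the left.

**(C) Convergence.** *Let $\Omega_n$ be uniformly bounded Dobrushin domains with mesh tending to 0, and let $\eta_n$ be their interfaces. Let $\varphi_n:\mathbb D\to\Omega_n$ be conformal maps sending $\pm1$ to the marked points and converging locally uniformly to a non-constant map. Then $\varphi_n^{-1}(\eta_n)$ converges in law to chordal $\mathrm{SLE}_\kappa$, uniformly up to reparametrization.*

For $q=2$ this is proved in [CDHKS, Theorem 2] and [KS]. No boundary regularity is needed for the conformal images; see also [Kar].

**(RSW) Crossings of general quads.** *There is a function $p$ with $p(L)\to0$ as $L\to\infty$ such that a quad of length at least $L$ has a crossing with probability at most $p(L)$, for every boundary condition.*

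This follows from [DMT, Theorem 1.2], or [CDH, Theorem 1.1] for $q=2$. Those theorems bound crossing probabilities away from 0 and 1 in terms of extremal length alone, and one cuts a long quad into many pieces. They concern domains bounded by primal circuits. A colour-0 crossing of $Q$ runs inside such a domain, namely an edge-connected component of the union of the primal faces contained in $\overline Q$. Colour 1 follows by duality. Fix $B_0$ with $p(B_0)\le1/2$.

**(QM) Quasi-multiplicativity.** *For $r_0\le r\le s\le R$ we have $\pi_\sigma(r,R)\asymp\pi_\sigma(r,s)\,\pi_\sigma(s,R)$.* See [CDH, Theorem 1.3] and [DMT, Proposition 6.3].

**(Sep) Arm separation.** This is proved in [CDH, Section 5] and [DMT, Section 6]. We use the formulation of [GMM, Theorem 1], which is valid for any law on colourings.

*Condition on a polychromatic arm event in $\Lambda_R\setminus\Lambda_r$, with $r<R/2$ and $R$ large. With probability at least $C^{-1}$, an exploration reveals disjoint paths from $\partial\Lambda_r$, of the required colours and order, which can be reached from outside $\Lambda_R$ through disjoint unexplored tubes of width $R/C$.*

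As usual, RSW in the tubes then prolongs the arms at constant cost, first within $\Lambda_{2R}$ and then along any disjoint corridors of fixed macroscopic shape.

Theorem 3 of [GMM] is the same statement at one end of a long rectangle, for crossings with any colour sequence and any sufficiently fine tiling. We use it only for the half-plane version of (1.2).

We also use standard facts on conformal maps [Law, Chapter 3]. For a domain $D\subset\mathbb H$ with bounded complement in $\mathbb H$, put
$$\operatorname{cap}_D(A)=\lim_{y\to\infty}\pi y\,\mathbb P^{iy}[\text{Brownian motion reaches $A$ no later than it exits }D].$$
This quantity is increasing in $D$ and is invariant under the mapping-out function. In $\mathbb H$, it is the length for a real interval and $4r$ for a half-disc of radius $r$. For a connected set touching $\mathbb R$ it is comparable to the diameter. The mapping-out function of a hull of radius $r$ moves points by at most $3r$.

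### 2.3 Two lemmas

**Lemma 3 (mixing).** *Let $\xi,\xi'$ be boundary conditions on a quad, and let $E$ be a set of interior edges. Suppose that each end either has one colour, the same under $\xi$ and $\xi'$, or is separated from $E$ by a subquad of length at least $B_0$. Then the two laws of the configuration on $E$ are within a factor $C(q)$ of each other.*

*Proof.* By comparing both with $\max(\xi,\xi')$, we may assume $\xi\le\xi'$. In both laws, wire together the sides and monochromatic ends of colour 1 and the primal vertices at or next to the corners. This merges boundedly many blocks, so it changes probabilities by a bounded factor.

Couple the two laws increasingly, $\omega\le\omega'$, one edge at a time. First reveal all $\omega'$-open paths that start from the remaining ends and run through interior vertices. If none crosses a separating subquad, the unrevealed edges have the same boundary condition in both configurations. We may then take $\omega=\omega'$ on $E$.

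Given the configuration on $E$, (RSW) shows that the separating subquads are not crossed with probability at least $1/4$. Hence $\mathbb P^\xi[A]\ge C^{-1}\mathbb P^{\xi'}[A]$ for events $A$ depending on $E$. The same argument for the dual configuration gives the reverse inequality. ∎

A sequence of quads $Q_n$ with mesh tending to 0 is *regular of length* $L\in(0,\infty)$ if:

- the $Q_n$ are uniformly bounded;
- $L(Q_n)\to L$;
- the uniformizing maps from the rectangles converge locally uniformly to a non-constant map.

By the Beurling and Koebe estimates, lattice triangles then have uniformly vanishing diameter in the uniformizing coordinates. So vertical segments can be approximated by lattice paths, which may be taken primal or dual. Write $Q_n[s,s']$ for a subquad cut out by approximations of the segments at abscissae $s$ and $s'$. These subquads form a regular sequence of length $s'-s$.

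**Lemma 4 (compactness).** *If $(Q_n)$ is regular and $\gamma_n$ are crossings with $L(Q_n^{\gamma_n})\le M$, then $(Q_n^{\gamma_n})$ has a regular subsequence.*

*Proof.* The lengths lie in $[L(Q_n),M]$. Work in the uniformizing rectangle of $Q_n$, and let $z_n$ be the conformal centre of $Q_n^{\gamma_n}$. Both ends of this quad have harmonic measure bounded below from $z_n$, and one of them is at distance at least $L(Q_n)/2$ from $z_n$.

By Beurling's estimate, the distance from $z_n$ to $\partial Q_n^{\gamma_n}$ is bounded below. By Koebe's theorem the same holds in the original plane. Montel's theorem completes the proof. ∎

## 3. The cascade and its inverse

**Definition.** We say that $[b\,|\,u,\lambda\,|\,t]$ *has exponent* $x$ if there are $B,C$ with the following property. For every regular sequence $(Q_n)$ of length $L$ with side colours $b,t$, and every choice of boundary conditions,
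$$\limsup_n\mathbb E\,F_{u,\lambda}(Q_n)\le Ce^{-xL},\tag{U}$$
$$\liminf_n\mathbb E\,F_{u,\lambda}(Q_n[B,L-B])\ge C^{-1}e^{-xL}\qquad\text{if }L>2B.\tag{L}$$

The boundary conditions are arbitrary, so these bounds also apply to subquads conditionally on their exterior. By (2.2), we may always increase $B$.

**Lemma 5 (cascade).** *Suppose that $[c\,|\,u,\lambda\,|\,t]$ has exponent $\mu>0$. Then $[b\,|\,cu,\lambda\,|\,t]$ has exponent $x$ if and only if $[b\,|\,c,\mu\,|\,t]$ has exponent $x$.*

*Proof.* We show that, for some $B'$ and $C$ and every regular sequence with side colours $b,t$,
$$\mathbb EF_{cu,\lambda}(Q_n)\le C\,\mathbb EF_{c,\mu}(Q_n)+o(1),\tag{3.1}$$
$$\mathbb EF_{c,\mu}(Q_n)\le C\,\mathbb EF_{cu,\lambda}(Q_n[B',L-B'])+o(1)\qquad\text{if }L>2B'.\tag{3.2}$$
Applied to $Q_n$ and to its subquads, these inequalities transfer both (U) and (L) in both directions.

Condition on the lowest crossing $\gamma$ of colour $c$. Put $Q'=Q_n^\gamma$ and $L'=L(Q')\ge L(Q_n)$. Fix $M$. By Lemma 4 and a subsequence argument, the hypothesis gives, uniformly over $\gamma$ with $L'\le M$,
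$$\mathbb E[F_{u,\lambda}(Q')\mid\gamma]\le Ce^{-\mu L'}+o(1),$$
$$\mathbb E[F_{u,\lambda}(Q'[B,L'-B])\mid\gamma]\ge C^{-1}e^{-\mu L'}-o(1)\qquad\text{if }L>2B.$$
If $L'>M$, the first conditional expectation is at most $p(M)$, and $e^{-\mu L'}\le e^{-\mu M}$. Let $n\to\infty$ and then $M\to\infty$. By (2.1) this proves (3.1). It also proves (3.2), once we know that
$$F_{u,\lambda}(Q'[B,L'-B])\le F_{cu,\lambda}(Q_n[B',L-B']).\tag{3.3}$$

To prove (3.3), consider a continuum crossing $Q'[B,B+1]$ lengthwise. Its extremal distance in $Q'$ from the left end is at most a constant $C(B)$. If it lay in the part of $Q_n$ with abscissa at least $B'-1$, this distance would be at least $(B'-1)/\pi$. For $B'$ large this is impossible.

By planar duality, $Q'[B,B+1]$ therefore contains a crosscut from $\gamma$ to the top that lies to the left of $Q_n[B',L-B']$. There is a similar crosscut on the right.

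Now take crossings realizing the left side of (3.3). Together with $\gamma$ and the top, they join the two crosscuts. So they restrict to crossings of $Q_n[B',L-B']$ in the same order. Likewise, every end-to-end curve above the highest crossing restricts to a curve above its restriction, so the length of the upper quad does not increase. This is (3.3). ∎

## 4. A chordal SLE estimate

In this section and the next, fix
$$t\in\{0,1\},\qquad \rho\ge m(1,t),\qquad \nu\in\{0,\kappa-4\},$$
and put
$$\lambda=h_{1t}(\rho),\qquad x=h_{0t}(\rho+2+\nu).$$

Let $\rho_0=0$ if $t=1$, and $\rho_0=\kappa-6$ if $t=0$. Let $\eta$ be $\mathrm{SLE}_\kappa(\rho_0)$ in $\mathbb H$ from 0 to $\infty$ with force point $-1$. Denote its Loewner maps by $g_s$ and its driving function by $W_s$.

Fix $v\ge1$. Let $X_s=g_s(-1)$. Let $V_s$ be the image of $v$, or of the rightmost real point of the hull once $v$ is swallowed. Put $\Theta=(W-X)/(V-X)$.

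For $Y\ge1+v$, let $T$ be the time at which $V-X=Y$. The union of $[-1,v]$ and the hull then has radius between $Y/4$ and $Y$. Let $G$ be the event that $T$ occurs before $\eta$ hits
$$J=\begin{cases}(-\infty,-1],&\nu=0,\\ (-\infty,-1]\cup[v,\infty),&\nu=\kappa-4.\end{cases}$$

**Lemma 6.** *There are $C$ and $\varepsilon_0>0$, independent of $Y$, such that*
$$\mathbb E\big[(g_T'(-1)/Y)^\lambda;\,G\big]\le CY^{-x},\qquad \mathbb E\big[(g_T'(-1)/Y)^\lambda;\,G'\big]\ge C^{-1}Y^{-x},$$
*where $G'=G\cap\{\Theta_T\ge\varepsilon_0,\ \operatorname{dist}(-1,\eta[0,T])\ge\varepsilon_0\}$.*

*Proof.* We have $h(a+a')=h(a)+h(a')+aa'/(2\kappa)$, $h(\nu)=0$ and $h(\kappa-6)=h(2)$. Hence
$$\lambda=h(\rho)-h(\rho_0),\qquad x-\lambda=\frac{\rho-\rho_0+\nu}{\kappa}+\frac{\rho\nu}{2\kappa}.$$

By [ScW, Theorem 6], weighting $\mathrm{SLE}_\kappa$ by the local martingale
$$g_s'(-1)^{h(\rho)}(W_s-X_s)^{\rho/\kappa}(V_s-W_s)^{\nu/\kappa}(V_s-X_s)^{\rho\nu/(2\kappa)}$$
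gives the law $\mathbb P^*$ of $\mathrm{SLE}_\kappa(\rho;\nu)$ with force points $-1$ and $v$. Divide by the same expression with $(\rho_0,0)$ in place of $(\rho,\nu)$. The density of $\mathbb P^*$ with respect to the law of $\eta$ is then $N_s/N_0$, where
$$N_s=g_s'(-1)^\lambda\,(V_s-X_s)^{x-\lambda}\,\Theta_s^{(\rho-\rho_0)/\kappa}(1-\Theta_s)^{\nu/\kappa}.$$

Both $\rho$ and $\kappa-4$ are at least $\kappa/2-2$. So under $\mathbb P^*$ the curve is continuous, transient and avoids $J$ [MS1]. For any event $A$ determined by time $T$, it follows that
$$\mathbb E\big[(g_T'(-1)/Y)^\lambda;\,G\cap A\big]=N_0Y^{-x}\,\mathbb E^*\big[\Theta_T^{-(\rho-\rho_0)/\kappa}(1-\Theta_T)^{-\nu/\kappa};\,A\big].\tag{4.1}$$

Use $\log(V-X)$ as time. Its differential is $2\,ds/((W-X)(V-W))$, and $T$ becomes deterministic. By Itô's formula, under $\mathbb P^*$ the process $\Theta$ solves the Jacobi stochastic differential equation with generator
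$$\tfrac\kappa4\theta(1-\theta)\,\partial_\theta^2+\tfrac12\big[(2+\rho)(1-\theta)-(2+\nu)\theta\big]\partial_\theta .$$
Pathwise uniqueness and comparison hold by the Yamada–Watanabe criterion. The invariant law is $\mathrm{Beta}\big(2(2+\rho)/\kappa,\,2(2+\nu)/\kappa\big)$.

The monotone functions $\theta^{-(\rho-\rho_0)/\kappa}$ and $(1-\theta)^{-\nu/\kappa}$ are integrable for this law, and their product is at most a constant times their sum. Compare $\Theta$ with the stationary process conditioned to start below, respectively above, $\Theta_0$. This bounds the expectation on the right of (4.1) uniformly in $Y$, which proves the upper bound.

The same moment bound shows that $\mathbb P^*[\Theta_T<\varepsilon_0]\le1/4$ for small $\varepsilon_0$. Also $\operatorname{dist}(-1,\eta)>0$ almost surely under $\mathbb P^*$. So $\mathbb P^*[G']\ge1/2$ for small $\varepsilon_0$. The integrand on the right of (4.1) is at least 1, and the lower bound follows. ∎

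## 5. The two patterns seen by one interface

**Proposition 7.** *Let $u=1$ if $\nu=0$, and $u=01$ if $\nu=\kappa-4$. Then $[0\,|\,u,\lambda\,|\,t]$ has exponent $x$.*

*Proof.* We may assume that $L$ is large. By passing to $Q_n[1,L-1]$, we may also assume that the left end is a primal lattice path and the right end is a dual one. Let $\mathbb P^D$ be the law in which the left end has colour 1 and the right end has colour 0. This is a Dobrushin boundary condition.

Map $Q_n$ onto $\mathbb H$ so that the top, the left end, the bottom and the right end become
$$(-\infty,-1],\qquad[-1,0],\qquad[0,y_n],\qquad[y_n,\infty).$$
Then $y_n\to y\asymp e^L$, and $|z|\asymp e^s$ on the image of the vertical segment at abscissa $s\in[1,L-1]$.

The interface $\eta_n$ starts at 0. It ends at $\infty$ if $t=1$, and at $-1$ if $t=0$. By (C) and the coordinate change of [ScW], its limit up to hitting the top is the curve $\eta$ of Section 4. We couple the curves so that they converge almost surely.

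**Step 1: the lower bound.** Take $v=1$ and $Y=y/K$, with $K$ a large constant. Let $S_n$ be the subquad between the half-circles of radii $K$ and $Y/K$. It contains $Q_n[B,L-B]$ for a large constant $B$. By (2.2) and Lemma 3, it suffices to bound $\mathbb E^DF_{u,\lambda}(S_n)$ from below.

Suppose that $G'$ holds. Let $O$ be the image under $g_T$ of the leftmost real point of the hull. View $g_T^{-1}(\mathbb H)$ as a continuum quad $\mathcal Q$ whose ends are the preimages of $[X_T,O]$ and $[W_T,\infty)$. Koebe's theorem gives $O-X_T\ge\varepsilon_0g_T'(-1)/4$, and $W_T-X_T\le Y$. Hence
$$e^{-L(\mathcal Q)}\ge C^{-1}g_T'(-1)/Y.$$

Every curve joining the ends of $\mathcal Q$ separates $g_T^{-1}[O,W_T]$ from infinity. That arc has capacity $W_T-O\ge\varepsilon_0Y-1$. So, for $K$ and $Y$ large, every such curve reaches radius $2Y/K$. The curve $\eta[0,T]$ also reaches that radius.

For large $n$, the part of $\eta_n$ approximating $\eta[0,T]$ stays away from $J$. Stop it on reaching radius $Y/K$. The vertices on its left then contain a colour-1 crossing $\gamma$ of $S_n$. If $\nu\neq0$, the vertices on its right contain a colour-0 crossing below $\gamma$.

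Remove from $\mathcal Q$ thin conformal neighbourhoods of its sides and of its right end. The resulting quad has length at most $L(\mathcal Q)+1$ and is at positive distance from $\eta[0,T]$. For large $n$, each curve joining its ends contains a curve crossing $S_n$ above $\gamma$. Thus $L(S_n^\gamma)\le L(\mathcal Q)+1$. Fatou's lemma and Lemma 6 give (L).

**Step 2: an auxiliary functional.** Fix a new constant $K>B_0$ and suppose $L\ge4K$. Write $Q^-=Q_n[0,L-K]$ and $Q^{\rm mid}=Q_n[K,L-K]$.

If $u=1$, set $F^*=F_{1,\lambda}(Q^-)$.

If $u=01$, let $F^*$ be the maximum of $e^{-\lambda L((Q^-)^\gamma)}$ over pairs $(\gamma,\zeta)$ such that:

- $\gamma$ is a colour-1 crossing of $Q^-$;
- $\zeta$ is a crossing of $Q^{\rm mid}$ of colour 0, endpoints included, lying below the restriction of $\gamma$;
- no colour-1 crossing of $Q_n[K,2K]$ lies strictly below the restriction of $\zeta$.

Set $F^*=0$ if there is no such pair. We claim that, for all boundary conditions,
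$$\limsup_n\mathbb EF^*\le C(K)\,e^{-xL}.\tag{5.1}$$

Given the edges of the closed subquad $Q^{\rm mid}$, the variable $F^*$ is increasing in the other edges. Monotonicity, together with Lemma 3 applied to $Q^{\rm mid}$, lets us pass at constant cost to the maximal boundary condition. Under it the left end has colour 1. A second application of Lemma 3, now to $Q^-$, lets us pass to $\mathbb P^D$. So it suffices to prove (5.1) under $\mathbb P^D$.

Choose $v=v(K)$ so that $Q_n[0,2K]$ lies within radius $v/2$. Choose $Y=y/C(K)$ so that the right end $\ell$ of $Q^-$ lies outside radius $100Y$. We may assume $Y\ge1+v$, since otherwise $L$ is bounded.

**Step 3: the contribution of $G$.** On $G$, let $g^{(n)}$ map out the part of $\eta_n$ that approximates $\eta[0,T]$. This part lies below every colour-1 crossing $\gamma$ of $Q^-$. Hence curves above $\gamma$ avoid it.

The derivative of $g^{(n)}$ decreases along $(-\infty,0)$. So $g^{(n)}([-1,0))$ has length at most $(g^{(n)})'(-1)$. Its distance from $g^{(n)}(\ell)$ is at least $Y$. Therefore
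$$e^{-L((Q^-)^\gamma)}\le C\,(g^{(n)})'(-1)/Y.$$
By Carathéodory convergence, $(g^{(n)})'(-1)\to g_T'(-1)$. Lemma 6 now gives $\limsup_n\mathbb E^D[F^*;G]\le CY^{-x}$.

**Step 4: the complement of $G$ contributes nothing.** Fix a small $\varepsilon>0$. Let $\tau$ be the first time that $\eta_n$ comes within $\varepsilon$ of $J$. Set $\tau=\infty$ if $\eta_n$ reaches radius $2Y$ first. Off $G$, we have $\tau<\infty$ for large $n$.

Condition on $\eta_n[0,\tau]$, with $\tau<\infty$. Let $z\in J$ be the point nearest to the tip, and let $I$ be the segment from the tip to $z$. For $2\varepsilon\le r\le1/4$, follow the circle of radius $r$ about $z$, starting from its real point farther from 0, until it meets $\eta_n[0,\tau]$. Call this arc $I_r$.

These arcs lie in the unbounded component of $\mathbb H\setminus(\eta_n[0,\tau]\cup I)$, where they separate $I$ from $\ell$. After lattice approximation of $I_{2\varepsilon}$ and $I_{1/4}$, the unexplored region between them is a quad $P$ with $L(P)\ge\log(1/\varepsilon)-C$. We check that $F^*>0$ forces a crossing of $P$.

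*Case $z\le-1$.* The sides of $P$ lie on the top and on the colour-0 side of the exploration. The path $\gamma$ cannot cross $\eta_n$, so it meets $I$ and then continues to $\ell$. It has colour 1 and avoids the top. Hence it contains a crossing of $P$.

*Case $z\ge v$.* Here $u=01$. The sides of $P$ lie on the bottom and on the colour-1 side of the exploration. Consider $\eta_n[0,\tau]$ after its last visit to the left end of $Q^{\rm mid}$. The vertices on its left contain a colour-1 crossing of $Q_n[K,2K]$. By the third condition in the definition of $F^*$, this part of $\eta_n$ lies above $\zeta$. So $\zeta$ separates the tip from $z$, meets $I$, and continues to $\ell$. It has colour 0 and avoids the bottom. Hence it contains a crossing of $P$.

By (RSW),
$$\mathbb P^D[F^*>0,\ \tau<\infty]\le p\big(\log(1/\varepsilon)-C\big)$$
for large $n$. Letting $\varepsilon\to0$ proves (5.1). For $u=1$, (5.1) and (2.2) give (U), so the proposition holds in that case.

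**Step 5: the upper bound for $u=01$.** Apply the case $u=1$ three times, using duality and Lemma 5. This shows that $[0\,|\,101,\lambda\,|\,t]$ has exponent $x'=h_{0t}(\rho+6)$. Since $6>\kappa-2$, we have $x'>x$. Choose $K$ so that $Ce^{-x'K}\le\frac12e^{-xK}$, where $C$ is the constant in (U) for the pattern $101$.

Let $N=\lfloor L/K\rfloor-3$. For $1\le i\le N$, let $Q^i=Q_n[iK,(i+1)K]$, with all cuts made along primal paths. For $1\le j\le N$, let $F_j^*$ be the functional $F^*$ of the quad $Q_n[(j-1)K,L]$, defined using the same cuts. Put $F^*_{N+1}=1$.

Take a pair $(\zeta,\gamma)$ realizing $F_{01,\lambda}(Q_n)$, and stop both paths when they first reach $\ell$. Call $Q^i$ *bad* if it has a colour-1 crossing strictly below the restriction of $\zeta$. A bad block contains the pattern $101$, with the restriction of $\gamma$ as its top crossing. If $Q^j$ is not bad, then the restrictions of $\gamma$ and $\zeta$ are admissible for $F_j^*$.

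Split according to the first block that is not bad. The serial rule gives
$$F_{01,\lambda}(Q_n)\le\sum_{j=1}^{N+1}F_j^*\prod_{i=1}^{j-2}F_{101,\lambda}(Q^i).$$
The factors in each term depend on disjoint sets of edges, and their bounds hold for all boundary conditions. By successive conditioning, the expectation of the $j$-th term has limit superior at most $C(K)\,2^{-j}e^{-xL}$. Summing over $j$ gives (U). ∎

## 6. All non-constant words

**Corollary 8.** *The pattern $[b\,|\,c,h_{ct}(\rho)\,|\,t]$ has exponent $h_{bt}(\rho+m(b,c))$ in each of the following cases:*

1. *$b\ne c$ and $\rho\ge m(c,t)$;*
2. *$b=c$ and $\rho\ge2+m(1-c,t)$.*

*Proof.* By duality we may take $b=0$. Case 1 is Proposition 7 with $u=1$.

In case 2, put $\lambda=h_{1t}(\rho-2)$. By Proposition 7, $[0\,|\,1,\lambda\,|\,t]$ has exponent $\mu=h_{0t}(\rho)>0$, and $[0\,|\,01,\lambda\,|\,t]$ has exponent $h_{0t}(\rho+\kappa-4)$. By the inverse direction of Lemma 5, $[0\,|\,0,\mu\,|\,t]$ has the latter exponent too. ∎

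**Theorem 9.** *Let $w=but$ be a non-constant word with $u$ non-empty. Then $[b\,|\,u,0\,|\,t]$ has exponent $h_{bt}(m(w))$.*

*Proof.* We use induction on the length of $u$. Since $\lambda=0$, the statement is unchanged when top and bottom are exchanged, that is, when $w$ is reversed.

If $u=c$ is a single letter, reverse $w$ if necessary so that $b\ne c$. Apply case 1 of Corollary 8 with $\rho=m(c,t)$.

Otherwise $w$ has at least four letters. Reverse it if necessary so that the word $w'$ obtained by deleting its first letter is non-constant. Write $w'=cu't$, where $u'$ is non-empty, and put $\rho=m(w')$. By induction, $[c\,|\,u',0\,|\,t]$ has exponent $h_{ct}(\rho)$.

If $c=t$, then $w'$ has at least two colour changes, so $\rho\ge4$. If $c\ne t$, then $w'$ has a colour change and at least one further pair, so $\rho\ge2+(\kappa-4)$. In both cases
$$\rho\ge2+m(1-c,t)>m(c,t).$$
So Corollary 8 applies for either value of $b$. Lemma 5 then gives the exponent $h_{bt}(\rho+m(b,c))=h_{bt}(m(w))$. ∎

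**Proof of (1.1) in the half-plane.** For fixed $M$ and $r\to\infty$, the rescaled half-annuli between radii $r$ and $Mr$ form a regular sequence of length $\log M+O(1)$. The upper bound is (U). The lower bound is (L), applied to the half-annulus between radii $r/C$ and $CMr$. ∎

## 7. Interior exponents

Rotate $\sigma$ so that $\sigma_1=0$ and $\sigma_k=1$. Write $u=\sigma_2\cdots\sigma_{k-1}$, $m_\circ=m_\circ(\sigma)\ge4$ and $\alpha=\alpha_\sigma$. By Theorem 9, $[0\,|\,u,0\,|\,1]$ has exponent
$$\lambda=h(m_\circ-2)-h(2)=\frac{(m_\circ-4)(m_\circ+4-\kappa)}{4\kappa}.$$
If $k=2$, then $\lambda=0$ and all requirements on $u$ below are void.

Let $\eta$ be $\mathrm{SLE}_\kappa$ in $\mathbb H$ from 0 to $\infty$. Put
$$Z_s=g_s(i)-W_s,\qquad Y_s=\operatorname{Im}Z_s,\qquad\theta_s=\arg Z_s,\qquad\Upsilon_s=Y_s/|g_s'(i)|.$$
By Koebe's theorem, $\Upsilon_s$ is within a factor 2 of the distance from $i$ to $\mathbb R\cup\eta[0,s]$. Let $T=T(\varepsilon)$ be the time at which $\Upsilon=\varepsilon$. The next lemma is a variant of [Wu2, Lemma 4.2] with no restriction on the angle in the upper bound.

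**Lemma 10.** *There are $C,R_0$ and $\theta_*>0$ such that, for all $\varepsilon<1$,*
$$\mathbb E[Y_T^\lambda;\,T<\infty]\le C\varepsilon^\alpha,$$
$$\mathbb E\big[Y_T^\lambda;\,T<\infty,\ \theta_T\in(\theta_*,\pi-\theta_*),\ \eta[0,T]\subset B(0,R_0)\big]\ge C^{-1}\varepsilon^\alpha.$$

*Proof.* Use $-\log\Upsilon$ as time. Then $\log Y$ decreases at rate $1/(2\sin^2\theta)$, and $\theta$ has generator
$$\tfrac\kappa8\partial_\theta^2+\tfrac{\kappa-4}4\cot\theta\,\partial_\theta.$$
Put $d=(m_\circ+4-\kappa)/\kappa$. We have
$$\lambda=\tfrac\kappa4d(d-1)+\tfrac{\kappa-4}2d,\qquad\alpha=\tfrac\lambda2+\tfrac{\kappa d}8.$$
These two identities say that $Y^\lambda\Upsilon^{-\alpha}\sin^d\theta$ is a local martingale.

Under the tilted law $\mathbb P^*$, the generator of $\theta$ is $\frac\kappa8\partial_\theta^2+\frac{m_\circ}4\cot\theta\,\partial_\theta$. Since $2m_\circ/\kappa>1$, this diffusion never reaches 0 or $\pi$. Hence, for events $A$ determined by time $T$,
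$$\mathbb E[Y_T^\lambda;\,T<\infty,\,A]=\varepsilon^\alpha\,\mathbb E^*[\sin^{-d}\theta_T;\,A].$$
The invariant density is proportional to $\sin^{2m_\circ/\kappa}\theta$, and $d<2m_\circ/\kappa$. Comparison with the stationary process, as in Lemma 6, bounds $\mathbb E^*[\sin^{-d}\theta_T]$ uniformly. This proves the upper bound. It also gives $\mathbb P^*[\theta_T\notin(\theta_*,\pi-\theta_*)]\le1/4$ for small $\theta_*$.

By [ScW], $\mathbb P^*$ is radial $\mathrm{SLE}_\kappa(m_\circ-2)$ aimed at $i$, with force point $\infty$. This curve does not hit its force point, and it converges to $i$ [MS4]. So it is almost surely bounded. Taking $R_0$ large gives the lower bound. ∎

**Proof of (1.1) in the plane.** Consider the square $\Lambda_4$ with mesh $\delta_n\to0$. Give the left half of its boundary colour 1 and the right half colour 0. The interface $\eta_n$ runs from the bottom midpoint to the top midpoint. Map the square to $\mathbb H$ so that these points go to 0 and $\infty$, and the centre goes to $i+o(1)$.

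Let $A(\varepsilon)$ be the $\sigma$-arm event in $\Lambda_1\setminus\Lambda_\varepsilon$. By bulk mixing, its probability is comparable to $\pi_\sigma(\varepsilon/\delta_n,1/\delta_n)$. By monotonicity in $\varepsilon$, we may assume that $\varepsilon$ is small and discard countably many values.

Take $T=T(C_0\varepsilon)$, with $C_0$ a large constant. Define $T_n$, and the values $Y_n,Z_n$ at that time, in the same way for $\eta_n$. Couple the curves so that $\eta_n\to\eta$.

The process $\Upsilon$ is strictly decreasing until $i$ is swallowed, and it is continuous under Carathéodory convergence. So, if its terminal value has no atom at $C_0\varepsilon$, then almost surely $\mathbf 1_{T_n<\infty}\to\mathbf 1_{T<\infty}$. On $\{T<\infty\}$ the stopped curves converge, and so do $Y_n$ and $Z_n$.

*Upper bound.* By (Sep), at constant cost we can require the arms to extend disjointly as follows.

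- Arms 1 and $k$ stay in the union of $\Lambda_2$ and the lower half of the square. They end on the bottom side, to the right and to the left of the midpoint respectively. In $\mathbb H$, this union lies within some fixed radius $R_1\ge1$.
- The other arms avoid the boundary and reach radius $100R_1$ in $\mathbb H$.

On this event, $\eta_n$ is trapped between arms 1 and $k$ until the time $\tau_n$ at which it reaches $\Lambda_\varepsilon$. So $T_n\le\tau_n<\infty$, and $\eta_n[0,\tau_n]$ stays within radius $R_1$. The other arms avoid the explored vertices.

Condition on such a curve $\eta_n[0,\tau_n]$. Let $f_n$ be the mapping-out function of the unexplored Dobrushin domain, shifted so that the tip goes to 0.

For $C_0$ large, Koebe's theorem shows that at time $T_n$ the image of $\Lambda_\varepsilon$ lies in $B(Z_n,Y_n/2)$. Its capacity is then at most $CY_n$, and capacity can only decrease up to time $\tau_n$. At that time $\Lambda_\varepsilon$ touches the tip. Hence $f_n(\Lambda_\varepsilon)$ lies within radius $CY_n+o(1)$.

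Arms $2,\dots,k-1$ must therefore cross the quad
$$f_n^{-1}\{CY_n+o(1)<|z|<1\},$$
whose sides have colours 0 and 1. If $CY_n\ge1/2$, we bound the probability of this by 1. If $Y_n$ is below a fixed threshold, we replace it by that threshold, which we send to 0 after $n\to\infty$. The remaining quads have regular subsequences, since the explored sets stay within radius $R_1$.

By (U), the conditional probability is thus at most $CY_n^\lambda+o(1)$, uniformly. Lemma 10 gives
$$\limsup_n\mathbb P[A(\varepsilon)]\le C\,\mathbb E[Y_T^\lambda;\,T<\infty]\le C\varepsilon^\alpha.$$

*Lower bound.* Suppose that $\eta$ satisfies the event in the lower bound of Lemma 10. Now let $f_n$ be the shifted mapping-out function of the unexplored domain at time $T_n$. Since the hull lies within radius $R_0$, there is a constant $R_2$ such that $f_n^{-1}\{|z|\ge R_2\}$ lies outside $\Lambda_2$.

Apply (L) to a half-annulus enlarged by a constant factor at both ends. With conditional probability at least $C^{-1}|Z_n|^\lambda-o(1)$, arms of colours $u$ cross
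$$f_n^{-1}\{|Z_n|/2<|z|<R_2\}.$$

Brownian motion from $Z_n$ exits $\mathbb H$ through $\mathbb R_+$ without leaving $\{|Z_n|/2<|z|<2|Z_n|\}$ with probability bounded below. The same holds for $\mathbb R_-$. By Beurling's estimate, the probability that its preimage in the square leaves $\Lambda_{C_1\varepsilon}$ before exiting tends to 0 as $C_1\to\infty$. So, for a large constant $C_1$, there is a crosscut from $\mathbb R_-$ to $\mathbb R_+$ in this smaller half-annulus whose preimage lies in $\Lambda_{C_1\varepsilon}$.

The colour-0 boundary arc of the unexplored domain, the $k-2$ arms and the colour-1 boundary arc are disjoint. They run from this crosscut to the outside of $\Lambda_2$, in this counterclockwise order. Restricting them to the annulus shows that $A(C_1\varepsilon)$ occurs. Since $|Z_n|\ge Y_n$, Fatou's lemma and Lemma 10 give
$$\liminf_n\mathbb P[A(C_1\varepsilon)]\ge C^{-1}\varepsilon^\alpha.\qquad∎$$

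## 8. Uniformity in the inner radius

**Proof of (1.2) in the plane.** Fix $M$. By (1.1), $\pi_\sigma(s,Ms)$ is within a factor $2C$ of $M^{-\alpha_\sigma}$ for all $s\ge s_0(M)$. Split the range from $r$ to $R$ into annuli of ratio $M$ and apply (QM). The scales below $s_0(M)$ and the last incomplete annulus contribute a factor depending only on $M$. Hence
$$\big|\log\pi_\sigma(r,R)+\alpha_\sigma\log(R/r)\big|\le C\,\frac{\log(R/r)}{\log M}+C(M).$$
Let $R/r\to\infty$ and then $M\to\infty$. This completes the proof of Theorem 1. ∎

**Proof of (1.2) in the half-plane.** The bound (U) holds for all boundary conditions, so it multiplies over disjoint half-annuli. This gives the upper bound as above. For the lower bound, the same iteration works once we know that, for a constant $K$,
$$\pi_w^+(r,R)\ge C^{-1}\,\pi_w^+(r,s)\,\pi_w^+(Ks,R)\tag{8.1}$$
whenever $r$, $s/r$ and $R/(Ks)$ exceed a large constant.

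We may use round half-annuli, since this changes the radii only by bounded factors. In logarithmic coordinates they are long, finely tiled rectangles. Apply the rectangle form of (Sep) to the inner half-annulus at its outer end, and to the outer half-annulus at its inner end.

For $K$ large, Lemma 3 shows that the two explorations are independent up to a constant factor. Here we regard a half-disc as a quad whose left end is a single edge. So both explorations succeed with probability at least $C^{-1}\pi_w^+(r,s)\,\pi_w^+(Ks,R)$.

On this event, join the $i$-th inner tube to the $i$-th outer tube by disjoint corridors of width comparable to $s$. By RSW, applied successively in each corridor and its two tubes, all the corresponding arms are joined with conditional probability bounded below. This proves (8.1), and with it Theorem 2. ∎
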